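\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\vs}{\vspace{2mm}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\R}{\mathbb{R}}

\title[The eigenvalues of quantum mirror curves]{The eigenvalues of quantum mirror curves and the phase constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quantizing the mirror curve of a toric Calabi--Yau threefold produces a positive operator on $L^2(\R)$, which is a finite sum of exponentials of the position and the momentum. The conjecture of Grassi, Hatsuda and Mari\~no predicts that its eigenvalues obey a quadratic Bohr--Sommerfeld rule up to an exponentially small error, at any fixed Planck constant. The leading term of this rule was proved by Laptev, Schimmer and Takhtajan for two families of curves. We prove the whole rule, with its constant term and the labeling of the eigenvalues, for all Newton polygons, all positive coefficients and all $\hbar>0$. The predicted Airy law for the fermionic spectral traces follows. To each edge of the polygon we attach a mutation intertwiner, made of a quantum dilogarithm and a Weil operator, as in the irreducible representations of the quantum Teichm\"uller space. The quantization rule is the phase obtained by composing these intertwiners around the polygon.
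\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The mirror of a toric Calabi--Yau threefold is encoded in a plane curve whose Newton polygon $\Delta$ is the toric diagram. Since 2000's, physicists have quantized this curve by imposing $[x,p]=\ii\hbar$ on its logarithmic coordinates \cite{ADKMV}. Suppose that the origin is an interior point of $\Delta$ and that the coefficients are positive. The result is then a positive operator on $L^2(\R)$, the {\em quantum mirror curve}
\begin{align}
\label{eq:O_intro}
O=\sum_{m=(m',m'')\in M} c_m\, e^{m'x+m''p},
\end{align}
where $M$ is a finite set with convex hull $\Delta$. For instance, local $\mathbb{P}^2$ gives $e^x+e^p+e^{-x-p}$. We write $e^{E_0}\le e^{E_1}\le\cdots$ for the eigenvalues.

\vs

Grassi, Hatsuda and Mari\~no \cite{GHM} conjectured that the Fredholm determinant
\begin{align}
\label{eq:Xi}
\Xi(u)=\det(1+uO^{-1})=\sum_{n\ge0}Z(n)\,u^n
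\end{align}
is determined by the enumerative invariants of the threefold. The conjecture was extended to curves of higher genus in \cite{CGM}, and its spectral part was reformulated in \cite{WZH}. The conjectured formulas consist of a polynomial part followed by a series of exponentially small terms. The polynomial part alone makes two sharp predictions, both at a {\em fixed} value of $\hbar$:
\begin{enumerate}
\item[(i)] there is an explicit quadratic polynomial $N$ such that $N(E_n)-n-\frac12$ is exponentially small in $E_n$;
\item[(ii)] the {\em fermionic spectral traces} $Z(n)$ are given by an Airy function, up to a relative error that is exponentially small in $\sqrt n$.
\end{enumerate}
The heuristic source of both is the Fermi gas method of Mari\~no and Putrov \cite{MP}. There, the classical energy curve is approximated by a polygon, and the corrections are attributed to its corners.

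\vs

Much less has been proved. Kashaev, Mari\~no and Zakany \cite{KMZ} used the quantum dilogarithm to show that $O^{-1}$ is of trace class for many curves. Laptev, Schimmer and Takhtajan \cite{LST} used coherent states to find the limit of $n/E_n^2$ for local $\mathbb{P}^1\times\mathbb{P}^1$ and for the three-term operators. Spectral equations for particular curves were derived by Kashaev and Sergeev \cite{KS} for complex $\hbar$, and by Babelon, Kozlowski and Pasquier \cite{BKP} for the $q$-Toda chains. To our knowledge, (i) and (ii) have remained open. The usual semiclassical calculus does not reach them. The terms of $O$ are translations in imaginary directions, and the energy curve turns each corner within a bounded number of quantum cells, however large the energy is.

\vs

Our method comes from the quantum Teichm\"uller theory. There, the intertwiner for a flip is the product of Faddeev's quantum dilogarithm $\Phi^h$ \cite{Fa} and a monomial part \cite{FG}, and it has two such decompositions, indexed by a tropical sign \cite{KN}. Kim \cite{Kim} realized the monomial part on an {\em irreducible} representation by means of the Shale--Weil intertwiners \cite{LV}. He showed that the two signs are related by the Weil operator of a transvection and by the constant
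\begin{align}
\label{eq:alpha}
\alpha_h^2=e^{\frac{\ii\pi}{12}(h+h^{-1})}.
\end{align}
A closed loop of flips then yields a phase constant, which is the product of powers of $\alpha_h$ and a Maslov factor.

\vs

We apply this computation to a different kind of loop, namely the boundary of $\Delta$. The terms of $O$ on one edge are conjugated by a quantum dilogarithm to the monomial at either end of the edge, and the two ends play the role of the two tropical signs. For an edge with two terms, this conjugation is classical \cite{W} \cite{KMZ}. A wave packet of high energy sees one edge at a time. After one revolution it has therefore been acted on by the product of the Weil operators of all the edges, together with their constants. We show that this product is $-e^{-2\pi\ii N(L)}$, where $L$ is the logarithm of the initial monomial. This is the origin of (i).

\vs

The analytic ingredient that justifies this picture is a locality estimate for $\log O$, valid for every $\hbar$ (Prop.\ref{prop:locality}). Its proof uses the weight method of Combes and Thomas \cite{CT}. We also borrow the use of coherent states for traces from \cite{LST}, and the averaging of a wave packet along a closed orbit from \cite{PU}. The exponents need not be integral. Let ${\rm vol}(E)$ be the area of the region of the $(x,p)$-plane where the classical function in eq.\eqref{eq:O_intro} is at most $e^E$.

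\begin{theorem}[summary of the results]
\label{thm:summary}
Let $M\subset\R^2$ be a finite set whose convex hull $\Delta$ contains the origin in its interior, let $c_m>0$, and let $\hbar>0$. Then $O^{-1}$ is of trace class, and there is $\delta>0$ such that
$$
{\rm vol}(E_n)-\frac{\hbar^2}{12}\,{\rm Area}(\Delta)=2\pi\hbar\Big(n+\frac12\Big)+O(e^{-\delta E_n}),\qquad n\to\infty .
$$
Up to an error of the same kind, the left hand side is an explicit quadratic polynomial in $E_n$. All but finitely many eigenvalues are simple, and $Z(n)$ obeys the Airy law of Cor.\ref{cor:Airy}.
\end{theorem}

This settles (i) and (ii). The exponentially small terms, which carry the enumerative content of the full conjecture, are bounded here but are not computed.

\section{The quantum mirror curves and the locality of their logarithms}

\subsection{The Schr\"odinger representation}
\label{subsec:Schrodinger}

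Let $V=\R^2$, with the skew form $v\wedge w=v'w''-v''w'$. Let $V^*$ be the phase space, with the Lebesgue measure $dz$. On $L^2(\R)$ put $p=-\ii\hbar\frac{d}{dx}$ and $\wh v=v'x+v''p$, so that $[\wh v,\wh w]=\ii\hbar\,v\wedge w$. This representation is irreducible. For $z\in V^*$, the unitary Weyl translation $D_z$ satisfies $D_z^*\,\wh v\,D_z=\wh v+v(z)$.

\vs

An \ul{\bf affine operator} is a self-adjoint operator $L=\wh v+b$ with $b\in\R$. Its \ul{\bf symbol} is the function $l(z)=v(z)+b$. For a real polynomial $k$ one has
\begin{align}
\label{eq:conjugation}
e^{-\ii k(L)}\,\wh w\,e^{\ii k(L)}=\wh w+\hbar\,(v\wedge w)\,k'(L).
\end{align}
Thus $e^{\ii k(L)}$ is a Weyl translation up to a phase when $k$ is linear, and is the \ul{\bf Weil operator} of an affine transvection when $k$ is quadratic.

\vs

Let $L,Y$ be affine operators with $[L,Y]=\ii\kappa$, $\kappa>0$. By the Stone--von Neumann theorem, we may identify the Hilbert space with $L^2(\R,dy)$ so that $Y=y$ and $L=\ii\kappa\frac{d}{dy}$. We call this the \ul{\bf $Y$-model}. In this model
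\begin{align}
\label{eq:shift}
(e^{sY+tL}\psi)(y)=e^{\ii st\kappa/2}\,e^{sy}\,\psi(y+\ii t\kappa),\qquad s,t\in\R,
\end{align}
whenever $\psi$ is holomorphic, and decays faster than every exponential, on a strip $|{\rm Im}\,y|<\sigma$ with $\sigma>|t|\kappa$. Let
$$
\mathscr G=\bigcap_{v\in V}{\rm Dom}(e^{\wh v}).
$$
This space is preserved by the translations and the Weil operators. By the Paley--Wiener and the three lines theorems, in any $Y$-model it consists of the entire functions that decay faster than every exponential on each horizontal strip.

\vs

Let $\Omega=(\pi\hbar)^{-1/4}e^{-x^2/2\hbar}$, let $\Omega_z=D_z\Omega$ be the coherent states, and let $g(z)=(\pi\hbar)^{-1}e^{-|z|^2/\hbar}$. We use the two standard identities
\begin{align}
\label{eq:coherent}
(k(L)\Omega_z,\Omega_z)=(g*k(l))(z),\qquad {\rm Tr}\,X=\frac1{2\pi\hbar}\int(X\Omega_z,\Omega_z)\,dz .
\end{align}
Here $L$ is affine with symbol $l$, the function $k$ has polynomial growth, and $X$ is a bounded positive operator.

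\subsection{The operator $O$ and the statement of the main theorem}
\label{subsec:statement}

Fix $M$, $c_m$ and $\hbar$ as in Thm.\ref{thm:summary}. Put $b_m=\log c_m$ and $L_m=\wh m+b_m$, with the symbol $l_m$. For a non-empty subset $I\subseteq M$, the form
$$
q_I(\psi)=\sum_{m\in I}\|e^{L_m/2}\psi\|^2,\qquad \psi\in\bigcap_{m\in I}{\rm Dom}(e^{\wh m/2}),
$$
is closed, densely defined and positive definite. Let $O_I$ be the associated self-adjoint operator, and let $H_I=\log O_I$. We write $O=O_M$ and $H=H_M$. By the following lemma, $O$ is the Friedrichs extension of eq.\eqref{eq:O_intro} from $\mathscr G$.

\begin{lemma}[the common core]
\label{lem:core}
The space $\mathscr G$ is a core for each form $q_I$.
\end{lemma}

{\it Proof.} Let $g_\epsilon$ be a Gaussian approximate identity on $V^*$. For $\psi$ in the form domain, put $\psi_\epsilon=\int g_\epsilon(z)D_z\psi\,dz$. Since $e^{\wh m/2}D_z=e^{m(z)/2}D_ze^{\wh m/2}$, we have $\psi_\epsilon\to\psi$ in the form norm. Applying $e^{\ii t\wh v}$ to $\psi_\epsilon$ amounts to translating $g_\epsilon$ by a vector linear in $t$, and multiplying it by the exponential of a function bilinear in $t$ and $z$. The result is entire in $t$, so $\psi_\epsilon\in\mathscr G$. \qed

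\vs

Let $m_1,\ldots,m_r$ be the vertices of $\Delta$ in the counterclockwise order, with the indices read modulo $r$. Abbreviate $L_j=L_{m_j}$ and $l_j=l_{m_j}$. To the $j$-th edge we attach the data
$$
M_j=M\cap[m_j,m_{j+1}],\quad d_j=m_j\wedge m_{j+1}>0,\quad \kappa_j=\hbar d_j,\quad Y_j=L_{j+1}-L_j .
$$
Then $[L_j,Y_j]=\ii\kappa_j$ and $\sum_jd_j=2\,{\rm Area}(\Delta)$. Let $y_j$ be the symbol of $Y_j$. In the coordinates $(y_j,l_j)$ one has $dz=dy_j\,dl_j/d_j$.

\vs

For $m\in M_j$, write $L_m=L_j+s_mY_j+\beta_m$ with $0\le s_m\le1$ and $\beta_m\in\R$. Put $y_+=\max(y,0)$, and define
\begin{align}
\label{eq:gamma}
P_j(y)=\sum_{m\in M_j}e^{s_my+\beta_m}=1+\cdots+e^y,\qquad
\gamma_j=\int_\R(\log P_j(y)-y_+)\,dy+\frac{\kappa_j^2}{24}.
\end{align}
Let $\lambda=\max_jl_j$. For large $E$, the polygon $\mathscr P(E)=\{\lambda\le E\}$ has $r$ sides, and its area is a quadratic polynomial $\mathscr A(E)$. Its corner $z_j(E)$ is the point where $l_j=l_{j+1}=E$. Define
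\begin{align}
\label{eq:N}
N(E)=\frac{\mathscr A(E)}{2\pi\hbar}-\sum_{j=1}^r\frac{\gamma_j}{2\pi\kappa_j}.
\end{align}
The leading coefficient of $N$ is $C={\rm Area}(\Delta^\circ)/2\pi\hbar$, where $\Delta^\circ=\{z:m(z)\le1,\ \forall m\in\Delta\}$ is the polar polygon.

\begin{theorem}[the quantization rule]
\label{thm:main}
The operator $H$ has discrete spectrum $E_0\le E_1\le\cdots$, and there is $\delta>0$ such that
$$
N(E_n)=n+\tfrac12+O(e^{-\delta E_n}),\qquad n\to\infty .
$$
In particular, all but finitely many eigenvalues are simple.
\end{theorem}

From now on, $c$ and $\delta$ denote small positive constants which may decrease from line to line. The symbol $\lesssim$ means an inequality up to a constant factor.

\vs

For $\emptyset\ne I\subsetneq J\subseteq M$, define the \ul{\bf gap}
$$
\Gamma_{I,J}(z)=\max_{m\in I}l_m(z)-\max_{m\in J\setminus I}l_m(z).
$$
Let $o_j$ be the midpoint of the side $\{m_j=1\}$ of $\Delta^\circ$. Let $\Sigma_j$ be the closed sector swept out by the rays through the broken line that runs along $\partial\Delta^\circ$ from $o_j$, through the vertex $\{m_j=m_{j+1}=1\}$, to $o_{j+1}$. These sectors tile $V^*$. For $0\ne z\in\Sigma_j$, the maximum of $m(z)$ over $m\in\Delta$ is attained only on the $j$-th edge. Hence, by compactness,
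\begin{align}
\label{eq:gap}
\Gamma_{M_j,M}(z)\ge c|z|-O(1),\qquad z\in\Sigma_j .
\end{align}

\begin{remark}
\label{rem:volume}
By eq.\eqref{eq:gap}, the level curve bounding ${\rm vol}(E)$ is given in $\Sigma_j$ by $l_j=E-\log P_j(y_j)+O(e^{-\delta E})$. The boundary of $\mathscr P(E)$ is given there by $l_j=E-(y_j)_+$. The two curves are exponentially close near the rays bounding $\Sigma_j$. Adding up the areas between them, we get
$$
2\pi\hbar\,N(E)={\rm vol}(E)-\tfrac{\hbar^2}{12}{\rm Area}(\Delta)+O(e^{-\delta E}).
$$
So Thm.\ref{thm:main} gives the formula of Thm.\ref{thm:summary}.
\end{remark}

\subsection{The located vectors}

The following notion applies to families of pairs $(\psi,z)$.

\begin{definition}
We say that $\psi$ is \ul{\bf located at} $z\in V^*$ if $\|e^{\wh v-v(z)}\psi\|\lesssim1$ for all $|v|\le\eta$. The number $\eta>0$ and the implied constant are required to be uniform over the family.
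\end{definition}

For a fixed $\xi\in\mathscr G$, the vector $D_z\xi$ is located at $z$. If $\psi$ is located at $z$, then $D_{z'}\psi$ is located at $z+z'$. Suppose that $\psi$ and $\psi'$ are located at $z$ and $z'$. Writing $(\psi,\psi')=(e^{\wh v}\psi,e^{-\wh v}\psi')$ and optimizing over $v$, we get
\begin{align}
\label{eq:overlap}
|(\psi,\psi')|\lesssim e^{-\delta|z-z'|}.
\end{align}

\subsection{The locality of the logarithm}

Let $f(s)=(1+e^s)^{-1}$. For $\mu\in\R$ put
$$
f_I(\mu)=f(H_I-\mu)=e^\mu(e^\mu+O_I)^{-1},\qquad f_\emptyset(\mu)={\rm Id}.
$$

\begin{proposition}[the locality of the logarithm]
\label{prop:locality}
Let $\psi$ be located at $z$, and let $I\subsetneq J\subseteq M$. The following hold uniformly in $z$ and $\mu$.
\begin{enumerate}
\item[\rm (1)] $\|f_J(\mu)\psi\|\lesssim e^{-\delta(l_m(z)-\mu)}$ for each $m\in J$.
\item[\rm (2)] $\|(f_J(\mu)-f_I(\mu))\psi\|\lesssim\sum_{m\in J\setminus I}e^{\delta(l_m(z)-\mu)}$.
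\item[\rm (3)] One has $\psi\in{\rm Dom}(H_J)$ and $H_J\psi=\int_\R({\bf 1}_{\mu>0}-f_J(\mu))\psi\,d\mu$. If $I\neq\emptyset$, then
$$
\|(H_J-H_I)\psi\|\lesssim e^{-\delta\,\Gamma_{I,J}(z)}.
$$
\end{enumerate}
\end{proposition}

{\it Proof.} For (1) and (2), conjugate by $D_z$ and divide $O_J$ by $e^\mu$. This replaces each $b_m$ by $l_m(z)-\mu$. So it suffices to treat the case $z=0$, $\mu=0$, with constants that do not depend on $b=(b_m)_{m\in J}$. Write $R(b)=(1+O_J)^{-1}$, and let $\eta\in(0,\frac12)$ be small.

\vs

(1) We have $O_J\ge e^{L_m}$ as forms. Hence
$$
\|R(b)\psi\|^2\le(R(b)\psi,\psi)\le((1+e^{L_m})^{-1}\psi,\psi)\le\|e^{-\eta L_m}\psi\|^2\lesssim e^{-2\eta b_m}.
$$

(2) Allow $b$ to be complex, with $|{\rm Im}\,b_m|\le\pi/3$ for all $m$. The form $\sum_{m\in J}e^{b_m}\|e^{\wh m/2}\,\cdot\,\|^2$ has a fixed domain, and its real part is at least $\frac12\sum_m|e^{b_m}|\,\|e^{\wh m/2}\,\cdot\,\|^2$. By the Lax--Milgram lemma, $R(b)$ is holomorphic in $b$ as a map from $L^2(\R)$ into this domain. Taking the real part of the equation $((1+O_J)u,u)=(\psi',u)$ for $u=R(b)\psi'$, we obtain
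\begin{align}
\label{eq:LM}
\|R(b)\|\le1,\qquad \|e^{L_m/2}R(b)\|\le\sqrt2 .
\end{align}

Now let $b$ be real, fix $m\in J$, and put $u=R(b)\psi$. Let $\omega\in\R^J$ have the entries $\omega_a=\hbar\,m\wedge a$, so that $\omega_m=0$. For real $t$, eq.\eqref{eq:conjugation} gives
$$
e^{\ii t\wh m}\,e^{L_m/2}u=e^{L_m/2}\,R(b-t\omega)\,e^{\ii t\wh m}\psi .
$$
By eq.\eqref{eq:LM}, and because $\psi$ is located at $0$, the right hand side extends to a bounded holomorphic function on the strip $|{\rm Im}\,t|\le\eta$. Therefore $e^{L_m/2}u\in{\rm Dom}(e^{\eta\wh m})$, and
$$
\|e^{(\frac12+\eta)L_m}u\|\lesssim e^{\eta b_m}.
$$
Also $\|u\|\lesssim1$. H\"older's inequality for the spectral measure of $L_m$ then gives
$$
\|e^{L_m/2}u\|\lesssim e^{\delta b_m},\qquad \delta=\frac{\eta}{1+2\eta}.
$$
Since $\partial_{b_m}R=-(e^{L_m/2}R)^*(e^{L_m/2}R)$, it follows that $\|\partial_{b_m}R(b)\psi\|\lesssim e^{\delta b_m}$.

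\vs

Replace $b_m$ by $b_m-t$ for all $m\in J\setminus I$, and integrate this estimate over $0\le t<\infty$. It remains to identify the limit as $t\to\infty$. A decreasing family of closed positive forms with a closable limit converges to the closure of this limit, in the strong resolvent sense \cite[Thm.VIII.3.11]{Kato}. By Lem.\ref{lem:core}, the closure is $q_I$, or the zero form if $I=\emptyset$. This proves (2).

\vs

(3) For $s\in\R$ one has $\int({\bf 1}_{\mu>0}-f(s-\mu))\,d\mu=s$. The vector-valued integral converges absolutely, by (1) and by (2) with $I=\emptyset$. The spectral theorem and Fatou's lemma then give the first assertion. For the second, put $a=\max_{m\in I}l_m(z)$ and $a'=\max_{m\in J\setminus I}l_m(z)$. Apply (1) to both $I$ and $J$ for $\mu\le\frac{a+a'}2$, and apply (2) for the other $\mu$. We get
$$
\|(H_J-H_I)\psi\|\lesssim\int_\R\min(e^{\delta(\mu-a)},e^{\delta(a'-\mu)})\,d\mu\lesssim e^{-\delta(a-a')/2}. \qed
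$$

\section{The mutation intertwiner for an edge of the Newton polygon}

Throughout this section we fix $j$ and work in the $Y_j$-model. We drop the index $j$ from $P$, $\kappa$, $\gamma$ and $Y$, and from the objects defined below.

\subsection{The quantum dilogarithm function of an edge}

Consider the logistic density
$$
K(y)=\frac{\pi}{2\kappa\cosh^2(\pi y/\kappa)}.
$$
It has mass $1$, mean $0$ and variance $\kappa^2/12$. Its Fourier transform is $\frac{\kappa s/2}{\sinh(\kappa s/2)}$. Define
$$
\phi=K*\log P,\qquad \theta(y)=\frac1\kappa\int_{-\infty}^y\phi(u)\,du .
$$
The integral of $K*y_+-y_+$ is half of the variance. So eq.\eqref{eq:gamma} can be written as
\begin{align}
\label{eq:gamma_phi}
\gamma=\int_\R(\phi(y)-y_+)\,dy .
\end{align}

\begin{lemma}[the analytic properties of $\theta$]
\label{lem:theta}
The function $\theta$ is holomorphic for $|{\rm Im}\,y|<\pi+\kappa/2$. One has:
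\begin{enumerate}
\item[\rm (1)] (the two ends) On each smaller strip, $\theta(y)=O(e^{\delta\,{\rm Re}\,y})$ for ${\rm Re}\,y\le0$, and $\theta(y)=\frac1\kappa(\frac{y^2}2+\gamma)+O(e^{-\delta\,{\rm Re}\,y})$ for ${\rm Re}\,y\ge0$.
\item[\rm (2)] (the difference equation) $\theta(y+\frac{\ii\kappa}2)-\theta(y-\frac{\ii\kappa}2)=\ii\log P(y)$ for real $y$.
\end{enumerate}
\end{lemma}

{\it Proof.} The arguments of the terms of $P(y)$ lie between $0$ and ${\rm Im}\,y$. So $\log P$ is holomorphic for $|{\rm Im}\,y|<\pi$. On smaller strips it is exponentially close to $0$ at the left end, and to $y$ at the right end. The function $K$ is holomorphic for $|{\rm Im}\,y|<\kappa/2$, and decays exponentially on smaller strips. The formula
$$
\phi(y+y')=\int_\R K(y-u)\log P(u+y')\,du
$$
extends $\phi$ to the asserted strip. It also shows that $\phi$ has the same behavior as $\log P$ at the two ends, because $K$ has mass $1$ and mean $0$. Integrating and using eq.\eqref{eq:gamma_phi}, we get (1).

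\vs

For (2), we must show that the average of $\phi$ over the segment $y+[-\frac{\ii\kappa}2,\frac{\ii\kappa}2]$ is $\log P(y)$. This averaging multiplies the Fourier transform of $\phi''=K*(\log P)''$ by $\frac{\sinh(\kappa s/2)}{\kappa s/2}$, which cancels the transform of $K$. So the two functions have the same second derivative. Both vanish at $-\infty$, hence they are equal. \qed

\vs

Define the unitary operators
$$
{\bf U}=e^{\ii\theta(Y)},\qquad {\bf W}=e^{\ii\gamma/\kappa}\,e^{\ii Y^2/2\kappa}.
$$
We call ${\bf U}$ the \ul{\bf mutation intertwiner} of the edge. The operator ${\bf W}$ is a Weil operator times a phase constant.

\begin{remark}
\label{rem:Phi}
Suppose $P=1+e^y$, and put $h=\kappa/2\pi$. Then ${\bf U}=\Phi^h(Y)^{-1}$ in the notation of \cite{Kim}. Moreover $\gamma=\frac{\pi^2}6+\frac{\kappa^2}{24}$, so $e^{\ii\gamma/\kappa}$ is the constant $\alpha_h^2$ of eq.\eqref{eq:alpha}. The operators ${\bf U}$ and ${\bf U}{\bf W}^{-1}=\Phi^h(-Y)$ correspond to the two tropical signs.
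\end{remark}

\subsection{The verification of the intertwining equations}

\begin{proposition}[the intertwining equations]
\label{prop:intertwining}
As self-adjoint operators,
$$
{\bf U}L_j{\bf U}^*=H_{M_j},\qquad {\bf W}L_j{\bf W}^*=L_{j+1}.
$$
On $\mathscr G$ one has $H_{M_j}=L_j+\phi(Y)$.
\end{proposition}

{\it Proof.} By Lem.\ref{lem:theta}(1), for real $y$ and $|\tau|\le\kappa/2+1$,
\begin{align}
\label{eq:modulus}
|e^{\ii\theta(y+\ii\tau)}|=e^{-\tau y_+/\kappa+O(1)}.
\end{align}
Let $\mathscr D$ be the space of holomorphic functions on $|{\rm Im}\,y|<\kappa/2+1$ that decay there faster than every exponential. It contains $\mathscr G$, and ${\bf U}\mathscr D=\mathscr D$ by eq.\eqref{eq:modulus}. For $\psi\in\mathscr D$, eq.\eqref{eq:shift} and Lem.\ref{lem:theta}(2) give
\begin{align*}
\|e^{L_j/2}{\bf U}^*\psi\|^2&=\int e^{2\,{\rm Im}\,\theta(y+\ii\kappa/2)}\,|\psi(y+\tfrac{\ii\kappa}2)|^2\,dy\\
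&=\int P(y)\,|\psi(y+\tfrac{\ii\kappa}2)|^2\,dy=q_{M_j}(\psi).
\end{align*}
By Lem.\ref{lem:core}, $\mathscr D$ is a core for $q_{M_j}$, and ${\bf U}^*\mathscr D=\mathscr D$ is a core for $e^{L_j/2}$. So the two closed forms coincide, which means $O_{M_j}={\bf U}e^{L_j}{\bf U}^*$. The other assertions follow from $L_j=\ii\kappa\frac d{dy}$. \qed

\subsection{The action on the located vectors}

At high energy, ${\bf U}$ acts as the tropical mutation $(y_j,l_j)\mapsto(y_j,\,l_j-(y_j)_+)$. This map bends the line $\{l_j=E\}$ onto the broken line $\{\max(l_j,l_{j+1})=E\}$.

\begin{lemma}[the tropical mutation]
\label{lem:tropical}
Let $\psi\in\mathscr G$ be located at the point with the coordinates $(y_j,l_j)=(a,e)$. One has:
\begin{enumerate}
\item[\rm (1)] ${\bf U}\psi$ is located at $(a,e-a_+)$, and ${\bf W}\psi$ is located at $(a,e-a)$.
\item[\rm (2)] $\|{\bf U}\psi-\psi\|\lesssim e^{\delta a}$ and $\|{\bf U}\psi-{\bf W}\psi\|\lesssim e^{-\delta a}$.
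\end{enumerate}
\end{lemma}

{\it Proof.} (1) The claim for ${\bf W}$ follows from ${\bf W}^*L_j{\bf W}=L_j-Y$ and ${\bf W}^*Y{\bf W}=Y$. For ${\bf U}$, let $s,t$ be small. By eq.\eqref{eq:shift} and eq.\eqref{eq:modulus},
$$
\|e^{sY+tL_j}{\bf U}\psi\|\lesssim\|e^{-tY_+}\,e^{sY+tL_j}\psi\| .
$$
Since $e^{-ty_+}\le e^{-ta_+}(e^{t(y-a)}+e^{-t(y-a)})$, the right hand side is $\lesssim e^{sa+t(e-a_+)}$.

\vs

(2) By Lem.\ref{lem:theta}(1), the function $e^{\ii\theta(y)}$ differs from $1$ by $O(e^{\delta y})$, and from $e^{\ii(y^2/2+\gamma)/\kappa}$ by $O(e^{-\delta y})$. Both bounds hold on all of $\R$. Now use $\|e^{\pm\delta Y}\psi\|\lesssim e^{\pm\delta a}$. \qed

\section{The phase constant for the composition around the polygon}

We restore the index $j$. We first count the eigenvalues on average, and then produce an eigenvalue near each point of a Bohr--Sommerfeld sequence. Comparing the two will show that no other large eigenvalue exists.

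\subsection{The smoothed counting function}

\begin{proposition}[the trace formula]
\label{prop:trace}
The operator $O^{-1}$ is of trace class, and as $\mu\to+\infty$
$$
{\rm Tr}\,f(H-\mu)=\int_\R N(E)\,(-f'(E-\mu))\,dE+O(e^{-\delta\mu})=N(\mu)+\frac{\pi^2C}3+O(e^{-\delta\mu}).
$$
\end{proposition}

{\it Proof.} Let $I$ be one of the sets $\{m_j\}$, $M_j$, $M$. Let $\lambda_I$ be the maximum of $l_m$ over the vertices of $\Delta$ that lie in $I$. It differs from $\max_{m\in I}l_m$ by a bounded function. Put
$$
G_I(z)=(f_I(\mu)\Omega_z,\Omega_z),\qquad G^0_I=g*f(\lambda_I-\mu),\qquad \varepsilon_I=G_I-G_I^0 .
$$
By Prop.\ref{prop:locality}(1), $G_M\lesssim e^{-\delta(\lambda-\mu)}$. This is integrable, because $\lambda(z)\ge c|z|-O(1)$. So $f(H-\mu)$ is of trace class by eq.\eqref{eq:coherent}. Since $O$ is injective, its spectrum is discrete and positive, and $O^{-1}$ is of trace class. Note also that $\varepsilon_{\{m_j\}}=0$, by eq.\eqref{eq:coherent}.

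\vs

\ul{\it The reduction to the edges.} Let $I\subsetneq J$ be two such sets. The functions $f(\lambda_I-\mu)$ and $f(\lambda_J-\mu)$ plainly obey the bounds of Prop.\ref{prop:locality}(1)--(2). Convolution with $g$ preserves these bounds up to constants. Hence
$$
|\varepsilon_J-\varepsilon_I|\lesssim\min\big(e^{\delta(\lambda_I-\mu-\Gamma_{I,J})},\,e^{-\delta(\lambda_I-\mu)}\big).
$$
Use the first bound when $\lambda_I\le\mu$, and the geometric mean with the weights $\frac13,\frac23$ otherwise. Wherever $\Gamma_{I,J}\ge-O(1)$, we get
\begin{align}
\label{eq:eps}
|\varepsilon_J-\varepsilon_I|\lesssim e^{-\delta(\Gamma_{I,J}+|\lambda_I-\mu|)}.
\end{align}
First take $J=M_j$, with $I=\{m_j\}$ where $y_j\le0$, and with $I=\{m_{j+1}\}$ where $y_j\ge0$. Then $\Gamma_{I,J}\ge c|y_j|-O(1)$, so
$$
|\varepsilon_{M_j}(z)|\lesssim e^{-\delta|z-z_j(\mu)|},\qquad z\in V^*.
$$
Next take $I=M_j$ and $J=M$. By eq.\eqref{eq:gap} and $|\lambda_I(z)-\mu|\ge\mu-O(1+|z|)$,
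$$
|\varepsilon_M(z)-\varepsilon_{M_j}(z)|\lesssim e^{-\delta(|z|+\mu)},\qquad z\in\Sigma_j .
$$
For large $\mu$, the corner $z_j(\mu)$ is at a distance at least $c\mu$ from the complement of $\Sigma_j$. Therefore
\begin{align}
\label{eq:sum_edges}
\int_{V^*}\varepsilon_M\,dz=\sum_j\int_{V^*}\varepsilon_{M_j}\,dz+O(e^{-\delta\mu}).
\end{align}

\vs

\ul{\it The contribution of one edge.} Let $n_j\in V^*$ satisfy $m_j(n_j)=m_{j+1}(n_j)=1$. Translation by $sn_j$ fixes $y_j$, and adds $s$ to $l_m$ for all $m\in M_j$. So $G_I(z+sn_j)=(f_I(\mu-s)\Omega_z,\Omega_z)$ for $I=M_j$ and $I=\{m_j\}$. By Prop.\ref{prop:locality}(3) and Prop.\ref{prop:intertwining},
$$
\int_\R(G_{M_j}-G_{\{m_j\}})(z+sn_j)\,ds=((L_j-H_{M_j})\Omega_z,\Omega_z)=-(g*\phi_j(y_j))(z).
$$
The same integral for $G^0_{M_j}-G^0_{\{m_j\}}$ equals $-(g*(y_j)_+)(z)$. Subtract, and integrate over $y_j$. By eq.\eqref{eq:gamma_phi}, we obtain $\int\varepsilon_{M_j}\,dz=-\gamma_j/d_j$.

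\vs

\ul{\it The classical term.} Finally,
$$
\int G_M^0\,dz=\int f(\lambda-\mu)\,dz=\int_\R\mathscr A(E)(-f'(E-\mu))\,dE+O(e^{-\mu}),
$$
because $\mathscr A(E)$ is the area of $\{\lambda\le E\}$ for all large $E$. Together with eq.\eqref{eq:coherent}, eq.\eqref{eq:sum_edges} and eq.\eqref{eq:N}, this gives the first equality. The second holds because $-f'$ is a probability density with mean $0$ and variance $\pi^2/3$. \qed

\subsection{The composition of the Weil operators}
\label{subsec:composition}

Let $E$ be large, and let $w_j$ be the midpoint of the side $\{l_j=E\}$ of $\mathscr P(E)$. Then $w_j=Eo_j+O(1)$. By eq.\eqref{eq:conjugation}, the group $e^{\ii tL_j}$ translates the phase space so that each $v\in V$ increases at the rate $\hbar\,m_j\wedge v$. In particular it moves along the $j$-th side, from $z_{j-1}(E)$ toward $z_j(E)$.

\vs

Let $z(t)$ be the motion on $\partial\mathscr P(E)$ with these velocities, starting at $z(0)=w_1$. Let
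$$
0=t_1<t_2<\cdots<t_{r+1}=T
$$
be the times at which it passes $w_1,w_2,\ldots,w_{r+1}=w_1$. We need two observations. First, on $[t_j,t_{j+1}]$ the coordinate $y_j$ increases at the constant rate $\kappa_j$, both before and after the corner. Second, choose $v$ with $m_j\wedge v=1$. Then $dz=dl_j\,dv$, and $v$ increases at the rate $\hbar$ along the $j$-th side. So this side contributes to $\mathscr A'(E)$ exactly $\hbar$ times the time spent on it. Thus
\begin{align}
\label{eq:period}
T=\mathscr A'(E)/\hbar=2\pi N'(E).
\end{align}

Define the vectors
$$
\xi_1=\xi=\Omega_{w_1},\qquad \xi_{j+1}={\bf W}_j\,e^{\ii(t_{j+1}-t_j)L_j}\,\xi_j .
$$
They belong to $\mathscr G$. By induction, using the first observation and Lem.\ref{lem:tropical}(1), $\xi_j$ is located at $w_j$. Each of the operators involved acts on the expectation values of $(x,p)$ exactly by its affine map. So the expectation value of $(x,p)$ in $\xi_j$ is exactly $w_j$.

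\begin{proposition}[the composition around the polygon]
\label{prop:composition}
There is a real constant $\vartheta$, defined modulo $\mathbb Z$, such that
$$
{\bf W}_r\cdots{\bf W}_2{\bf W}_1=e^{2\pi\ii\vartheta}\,e^{-2\pi\ii N(L_1)}.
$$
Consequently, $e^{-\ii TE}\xi_{r+1}=e^{-2\pi\ii(N(E)-\vartheta)}\,e^{-2\pi\ii C(L_1-E)^2}\xi$.
\end{proposition}

{\it Proof.} Denote the product by ${\bf M}$. It does not depend on $E$. Conjugation by ${\bf M}$ preserves the space of affine operators, and it fixes $L_1$ by Prop.\ref{prop:intertwining}. Choose $v$ with $m_1\wedge v=1$. Since commutators are preserved, ${\bf M}^*\wh v\,{\bf M}-\wh v$ is an affine function of $L_1$. By eq.\eqref{eq:conjugation} and the irreducibility of the Schr\"odinger representation, it follows that ${\bf M}=e^{-2\pi\ii Q(L_1)}$ for a real polynomial $Q$ of degree at most $2$.

\vs

Moving each ${\bf W}_j$ to the left by Prop.\ref{prop:intertwining}, we get $\xi_{r+1}={\bf M}e^{\ii TL_1}\xi$. The expectation value of $\wh v$ is the same in $\xi_{r+1}$ and in $\xi$. By eq.\eqref{eq:conjugation}, this says $T=2\pi Q'(E)$. In view of eq.\eqref{eq:period}, $Q'(E)=N'(E)$ for all large $E$, so $Q=N-\vartheta$ for a constant $\vartheta$. The last formula is the Taylor expansion of $N$ at $E$. \qed

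\subsection{The quasimodes}

For $t\in[t_j,t_{j+1}]$, put
$$
\psi_j(t)={\bf U}_j\,e^{\ii(t-t_j)L_j}\xi_j=e^{\ii(t-t_j)H_{M_j}}\,{\bf U}_j\xi_j .
$$

\begin{lemma}[the propagation of a wave packet]
\label{lem:propagation}
For $t\in[t_j,t_{j+1}]$, the vector $\psi_j(t)$ is located at $z(t)$, and $e^{\ii tH}\xi=\psi_j(t)+O(e^{-\delta E})$ in norm. Moreover $e^{\ii TH}\xi=\xi_{r+1}+O(e^{-\delta E})$.
\end{lemma}

{\it Proof.} The first assertion follows from Lem.\ref{lem:tropical}(1) and the first observation in \S\ref{subsec:composition}. The point $z(t)$ lies within a bounded distance of $\Sigma_j$, and $|z(t)|\ge cE$. So eq.\eqref{eq:gap} and Prop.\ref{prop:locality}(3) give $\psi_j(t)\in{\rm Dom}(H)$ and
$$
\Big\|\frac d{dt}\,e^{-\ii tH}\psi_j(t)\Big\|=\|(H-H_{M_j})\psi_j(t)\|\lesssim e^{-\delta E}.
$$
Next, $y_j(w_j)\le-cE$ and $y_j(w_{j+1})\ge cE$. So Lem.\ref{lem:tropical}(2) gives
$$
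\psi_j(t_j)=\xi_j+O(e^{-\delta E}),\qquad \psi_j(t_{j+1})=\xi_{j+1}+O(e^{-\delta E}).
$$
Integrate over the $r$ intervals in turn. Their total length is $T=O(E)$, and this factor is absorbed by decreasing $\delta$. \qed

\begin{proposition}[the existence of the eigenvalues]
\label{prop:quasimode}
If $E$ is large and $N(E)-\vartheta\in\mathbb Z$, then $H$ has an eigenvalue within $O(e^{-\delta E})$ of $E$.
\end{proposition}

{\it Proof.} Consider the entire function $k(s)=(e^{-2\pi\ii Cs^2}-1)/s$, and put
$$
\xi'=k(L_1-E)\xi=D_{w_1}\,k(\wh m_1)\Omega,\qquad u=\ii\int_0^Te^{\ii t(H-E)}\xi\,dt-\xi'.
$$
The function $k$ grows at most exponentially on each horizontal strip, so $k(\wh m_1)\Omega\in\mathscr G$. Hence $\xi'$ is located at $w_1$. Since $\Gamma_{\{m_1\},M}(w_1)\ge cE$, Prop.\ref{prop:locality}(3) gives
$$
(H-E)\xi'=(L_1-E)\xi'+O(e^{-\delta E})=e^{-2\pi\ii C(L_1-E)^2}\xi-\xi+O(e^{-\delta E}).
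$$
By Lem.\ref{lem:propagation}, Prop.\ref{prop:composition} and the hypothesis on $E$, it follows that
$$
(H-E)u=e^{\ii T(H-E)}\xi-\xi-(H-E)\xi'=O(e^{-\delta E}).
$$

It remains to bound $\|u\|$ from below. Let $3t_*$ be the time at which $z(t)$ reaches the corner $z_1(E)$, so that $t_*\ge cE$. The unit vector $\zeta=e^{\ii t_*(L_1-E)}\xi$ is located at $z(t_*)$.

\vs

For $0\le t\le2t_*$ we have $\Gamma_{\{m_1\},M}(z(t))\ge cE$. Arguing as in Lem.\ref{lem:propagation}, we get $e^{\ii tH}\xi=e^{\ii tL_1}\xi+O(e^{-\delta E})$ for these $t$. Hence
$$
\int_0^{2t_*}(e^{\ii t(H-E)}\xi,\zeta)\,dt=\int_{-t_*}^{t_*}e^{-\hbar|m_1|^2s^2/4}\,ds+o(1),
$$
which tends to a positive constant as $E\to\infty$.

\vs

For $2t_*\le t\le T$ we have $|z(t)-z(t_*)|\ge cE$. So Lem.\ref{lem:propagation} and eq.\eqref{eq:overlap} show that the rest of the integral contributes $O(e^{-\delta E})$ to $(u,\zeta)$. The same is true of $\xi'$. Thus $\|u\|\ge|(u,\zeta)|\ge c$. The spectral theorem now gives ${\rm dist}(E,{\rm spec}\,H)\lesssim e^{-\delta E}$, and the spectrum is discrete by Prop.\ref{prop:trace}. \qed

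\subsection{A proof of the main theorem and the value of the phase constant}

Here we prove Thm.\ref{thm:main}. Fix a real representative of $\vartheta$ and a large integer $n_0$. For $n\ge n_0$, let $\wh E_n$ be the large solution of $N(\wh E_n)=n+\vartheta$. By Prop.\ref{prop:quasimode}, there are eigenvalues
$$
E_n'=\wh E_n+O(e^{-\delta\wh E_n}),\qquad n\ge n_0 .
$$
The spacing of the $\wh E_n$ is comparable to $1/\wh E_n$. So the sequence $E_n'$ is strictly increasing if $n_0$ is large enough. Remove one copy of each $E'_n$ from the list of the eigenvalues with multiplicities, and call the remaining list $\mathscr R$.

\vs

Let $S(s)=s-\lfloor s\rfloor-\frac12$. For $E\ge\wh E_{n_0}$, the number of $n\ge n_0$ with $\wh E_n\le E$ is
$$
N(E)-\vartheta-n_0+\tfrac12-S(N(E)-\vartheta).
$$
Integrate this counting function against $-f'(E-\mu)$, and let $\mu\to+\infty$. The range $E<\wh E_{n_0}$ contributes $o(1)$. The function $S$ has a bounded primitive, $|f''|\le|f'|$, and $N'(E)\to\infty$. So an integration by parts shows that the term with $S$ also contributes $o(1)$. Hence
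$$
\sum_{n\ge n_0}f(\wh E_n-\mu)=\int_\R N(E)(-f'(E-\mu))\,dE-\vartheta-n_0+\tfrac12+o(1).
$$
Since $\sum_n|E'_n-\wh E_n|<\infty$, dominated convergence allows us to replace $\wh E_n$ by $E_n'$ on the left. Subtracting the result from Prop.\ref{prop:trace}, we get
$$
\lim_{\mu\to+\infty}\ \sum_{E\in\mathscr R}f(E-\mu)=n_0+\vartheta-\tfrac12 .
$$
By monotone convergence, the left hand side is the cardinality of $\mathscr R$. So $\mathscr R$ is finite and $\vartheta\in\frac12+\mathbb Z$. We may therefore take $\vartheta=\frac12$ from the start, and then $\mathscr R$ has exactly $n_0$ members. It follows that $E_n=E_n'$ for all large $n$. Finally $N(E'_n)-N(\wh E_n)=O(E_ne^{-\delta E_n})$, and the theorem follows after decreasing $\delta$. \qed

\begin{remark}
The proof has determined the phase constant in Prop.\ref{prop:composition}:
$$
{\bf W}_r\cdots{\bf W}_1=-e^{-2\pi\ii N(L_1)}.
$$
The factors $e^{\ii\gamma_j/\kappa_j}$, which equal $\alpha_h^2$ in the case of Rem.\ref{rem:Phi}, account for the sum in eq.\eqref{eq:N}. The sign is the Maslov factor of one full turn, and it accounts for the shift $\frac12$.
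\end{remark}

\section{The conclusion and further questions}

\subsection{The Airy law for the fermionic spectral traces}

Define the real numbers $E_*$ and $B$ by
$$
N(E)=C(E-E_*)^2+B-\frac{\pi^2C}3 .
$$

\begin{corollary}[the Airy law]
\label{cor:Airy}
There is a real constant $A$ such that the coefficients in eq.\eqref{eq:Xi} satisfy
$$
Z(n)=e^{A-nE_*}\,C^{-1/3}\,{\rm Ai}\big(C^{-1/3}(n-B)\big)\,\big(1+O(e^{-\delta\sqrt n})\big).
$$
In particular, $-\log Z(n)\sim\frac23C^{-1/2}n^{3/2}$.
\end{corollary}

{\it Proof.} Multiplying $O$ by $e^{-E_*}$, we may assume $E_*=0$. The function $F(\mu)=\log\Xi(e^\mu)$ is holomorphic for $|{\rm Im}\,\mu|<\pi$, and $F'(\mu)=\sum_nf(E_n-\mu)$. For $|{\rm Im}\,\mu|\le2$ one has $|f(s-\mu)|\lesssim f(s-{\rm Re}\,\mu)$. So, by Prop.\ref{prop:trace}, the function $F'(\mu)-C\mu^2-B$ is $O(|\mu|^2)$ on this strip as ${\rm Re}\,\mu\to+\infty$, and is $O(e^{-\delta\mu})$ on the real axis.

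\vs

Apply the two constants theorem in the rectangles $[a-1,a+1]+\ii[0,\pm2]$. It shows that this function is $O(e^{-\delta\,{\rm Re}\,\mu})$ for $|{\rm Im}\,\mu|\le1$. Integrating, we find a real constant $A$ with
$$
F(\mu)=\tfrac C3\mu^3+B\mu+A+O(e^{-\delta\,{\rm Re}\,\mu}),\qquad |{\rm Im}\,\mu|\le1 .
$$
Put $\mu_0=\sqrt{(n-B)/C}$ and $\Psi(\mu)=\frac C3\mu^3+(B-n)\mu+A$. Then
$$
Z(n)=\frac1{2\pi}\int_{-\pi}^\pi\Xi(e^{\mu_0+\ii t})\,e^{-n(\mu_0+\ii t)}\,dt,\qquad {\rm Re}\,\Psi(\mu_0+\ii t)=\Psi(\mu_0)-C\mu_0t^2 .
$$
On $|t|\le1$ the integrand is $e^{\Psi(\mu_0+\ii t)}(1+O(e^{-\delta\mu_0}))$. On $1\le|t|\le\pi$ its modulus is at most its modulus at $t=1$, since each factor $|1+e^{\mu_0+\ii t-E_k}|$ decreases with $|t|$. Therefore
$$
Z(n)=\frac1{2\pi}\int_\R e^{\Psi(\mu_0+\ii t)}\,dt+O(e^{\Psi(\mu_0)-\delta\mu_0}).
$$
The main term is $e^AC^{-1/3}{\rm Ai}(C^{-1/3}(n-B))$, which is asymptotic to $e^{\Psi(\mu_0)}/\sqrt{4\pi C\mu_0}$. This gives the stated relative error. \qed

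\vs

Together with Thm.\ref{thm:main}, Rem.\ref{rem:volume} and Prop.\ref{prop:trace}, this completes the proof of Thm.\ref{thm:summary}.

\subsection{The three-term operators, and the exponentially small terms}

For $O=e^x+e^p+e^{-sx-tp}$ with $s,t>0$, the numbers $d_j$ are $1,s,t$. So eq.\eqref{eq:N} reads
$$
N(E)=\frac{(s+t+1)^2}{4\pi\hbar\,st}\,E^2-\frac{\pi}{12\hbar}\Big(1+\frac1s+\frac1t\Big)-\frac{\hbar\,(s+t+1)}{48\pi}.
$$
The first term is the one proved in \cite{LST}, and the others agree with the prediction of Hatsuda \cite{Hat}. For local $\mathbb P^2$ at $\hbar=2\pi$, the rule becomes $E_n\approx\frac\pi3\sqrt{8n+6}$. This gives $2.5651$ and $3.9183$ for $n=0,1$, to be compared with the numerical values $2.5626$ and $3.9182$ of \cite{GHM}.

\vs

Two parts of the conjecture of \cite{GHM} are not proved here. One is the value of the constant $A$, which depends on the low eigenvalues too. The other is the series of the exponentially small terms. In our argument these terms arise when a wave packet near one corner feels the monomials of the other edges. It is natural to expect that they can be removed order by order by further quantum dilogarithms, and that the phases of these would reproduce the series of \cite{WZH}. Doing so would require a version of Prop.\ref{prop:locality} with large exponential weights, which we do not have.

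\end{document}
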